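\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\Hd}{\mathcal{H}^d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Roughness and the Critical Dimension for Minimal Surfaces in Poissonian Random Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hypersurfaces of least weighted area in $\R^{d+1}$, $d\ge2$, spanning a flat contour of size $L$. The weight is an isotropic local function of a Poisson process. The disorder need not be weak and the surfaces need not be graphs. We prove that the height is at most $L^{(4-d)/4+o(1)}$ for $d=2,3$ and at most $L^{o(1)}$ for $d\ge4$. For a medium with soft spherical defects and $d=2,3$, we prove that the mean height is at least $L^{(4-d)/5-o(1)}$. Thus power-law roughness occurs exactly for $d<4$, as predicted in physics. Such bounds were previously known for the harmonic approximation of the area functional.
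\end{abstract}

\noindent\textbf{Keywords:} minimal surfaces, random environment, roughness exponent, surface tension, homogenization, First Passage Percolation

\smallskip
\noindent\textbf{MSC 2020:} 60K37, 82B44, 49Q05, 35B27

\section{Introduction}

An interface in a disordered medium gives up flatness in order to pass through cheap regions. If it is $d$-dimensional and attached to a flat contour of size $L$, its height is expected to be of order $L^\xi$. A basic prediction of the theory of domain walls \cite{HH,F} is that in a continuous medium $\xi>0$ for $d<4$ and $\xi=0$ for $d\ge4$.

For $d=1$, the interface is a geodesic of First Passage Percolation, and versions of the bounds $3/5\le\xi\le3/4$ are classical \cite{LNP,HN}. For $d\ge2$, surfaces of minimal random weight were introduced by Kesten \cite{K}. Laws of large numbers and variance bounds for the minimal weight are available, see \cite{K,CDSZ,DG}. On the lattice, weak disorder leaves the interface rigid for $d\ge3$ \cite{BGP}, while solid-on-solid interfaces with $d=2$ have no translation-covariant states \cite{BK}. None of these results gives the predicted power laws.

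The closest earlier work is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}. They replace the surface by the graph of a function on $\Z^d$ and the area by the Dirichlet energy. For this harmonic model they prove
\begin{equation}\label{eq:xi}
\frac{4-d}{5}\le\xi\le\frac{4-d}{4},\qquad d\le3,
\end{equation}
as well as sub-power-law delocalization for $d=4$ and localization for $d\ge5$. Their proofs rest on an exact identity for the change of a quadratic energy under a vertical shear.

In this paper we prove \eqref{eq:xi}, and $\xi=0$ for $d\ge4$, for the geometric problem itself, where one minimizes
\[
\int_\Sigma a_\omega(x)\,\dd\Hd(x)
\]
over all interfaces $\Sigma$, with overhangs and arbitrary topology allowed. Here $a_\omega$ is built from a Poisson process $\omega$. To our knowledge, this is the first proof of the predicted critical dimension for a model of this kind.

Our starting point is the method that Bakhtin and Edidin \cite{BE}, following Bakhtin and Dow \cite{BD}, use to prove differentiability of shape functions. One deforms the Poisson points and the minimizer together by a volume-preserving map. The law of the environment is unchanged, and the cost obeys a one-sided Taylor bound, which they call approximate linear domination. Comparing this bound with the limiting cost identifies the average of the linear term along the minimizer. For surfaces, the linear term is a stress tensor.

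A vertical shear controls the stress, but not the height. We therefore \emph{bend} the environment, using an incompressible version of the Kirchhoff displacement of a thin plate. Near the reference plane this is a rotation up to a strain proportional to the height. Since the medium is isotropic, rotations cost nothing, and the linear term is the height multiplied by the stress. Linear domination identifies the average stress, and concentration, used as in \cite{DEHP}, shows that the linear term is small. Hence the height is approximately harmonic. A blow-up argument in the style of Simon \cite{S} turns this into a H\"older estimate. No rate of homogenization is needed. This matters because cutting and pasting surfaces at scale $r$ produces errors of order $r^{d-1}$, which exceed the fluctuation bound $r^{d/2}$ when $d\ge3$.

Section~\ref{sec:setting} contains the model and the statements, and Section~\ref{sec:examples} gives examples. The upper bound is proved in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:lower}. The standard facts on homogenization are proved in Section~\ref{sec:hom}.

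\section{The Setting And Main Results}\label{sec:setting}

Let $d\ge2$ and $n=d+1$. We write $x=(x',x_n)\in\R^d\times\R$. Open balls in $\R^n$ are denoted by $B(x,r)$, and $B_r=B(0,r)$. The centered ball of radius $r$ in $\R^d$ is $D_r$, and $v_d=|D_1|$. For matrices, $A:B=\operatorname{tr}(A^\top B)$.

Interfaces are boundaries of sets $U\subset\R^n$ of locally finite perimeter, for which we refer to \cite{M}. The reduced boundary is $\partial^*U$ and its outer normal is $\nu$. For a continuous weight $a$ and a Borel set $O$, let
\[
E_a(U;O)=\int_{\partial^*U\cap O}a\,\dd\Hd,\qquad P(U;O)=E_1(U;O).
\]
Let $\omega$ be a Poisson process on $\R^n$ of any intensity $\lambda>0$. The weight $a_\omega(x)$ is measurable in $\omega$ and continuous in $x$.

\smallskip\noindent
\textbf{Assumption (A1).} There is $\Lambda<\infty$ with the following properties.
\begin{itemize}
\item $1\le a_\omega(x)\le\Lambda$, and $a_\omega(x)$ depends only on $\omega\cap B(x,1)$.
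\item $a_{g\omega}(gx)=a_\omega(x)$ for every rigid motion $g$.
\item There is a measurable matrix field $M_\omega(x)$ with $|M_\omega|\le\Lambda$ such that for every smooth diffeomorphism $\Phi$ of $\R^n$ with $|\nabla\Phi-I|\le1/2$,
\begin{equation}\label{eq:dom}
\begin{split}
a_{\Phi\omega}(\Phi x)\le a_\omega(x)&+M_\omega(x):(\nabla\Phi(x)-I)\\
&+\Lambda\sup_{B(x,2)}\big(|\nabla\Phi-I|^2+|\nabla^2\Phi|\big).
\end{split}
\end{equation}
\end{itemize}

Constant weights satisfy (A1), so a lower bound on the height needs more. We prove it for the following medium with soft spherical defects. We check in Section~\ref{sec:examples} that it satisfies (A1).

\smallskip\noindent
\textbf{Assumption (A2).} $a_\omega(x)=f(\dist(x,\omega)^2)$, where $f\in C^2([0,\infty))$ is nondecreasing, constant on $[1,\infty)$, and satisfies $f(0)=1$, $f'(0)>0$.

\smallskip
For a unit vector $e$, let $\Pi(x,e)=\{y:\langle y-x,e\rangle<0\}$, and let $\Pi=\Pi(0,e_n)$. For a closed ball $B$ centered at $x$, define
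\[
m_a(B,e)=\min\big\{E_a(U;B):\ U\triangle\Pi(x,e)\subset B\big\}.
\]
The minimum is attained by compactness and lower semicontinuity. Our object of study is
\[
G_L(\omega)=m_{a_\omega}(\overline B_L,e_n).
\]
If $U$ is a minimizer for $G_L(\omega)$, its \emph{interface} $\Sigma$ is the support of the measure $P(U;\cdot)$. It meets every vertical line and coincides with $\{x_n=0\}$ outside $\overline B_L$. Its maximal and mean heights are
\[
H_L=\max_{x\in\Sigma}|x_n|,\qquad W_L=L^{-d}\int_\Sigma|x_n|\,\dd\Hd .
\]
By Lemma~\ref{lem:density} below, $W_L\le CH_L$.

The first statement is of a standard type, cf.\ \cite{CDSZ}. It defines the surface tension $\sigma$.

\begin{theorem}\label{thm:sigma}
Under Assumption (A1), there is $\sigma\in[1,\Lambda]$ such that $\E G_L/(v_dL^d)\to\sigma$ as $L\to\infty$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm:upper}
Suppose (A1) holds and $\max\{(4-d)/4,\,0\}<\alpha<1$. There is $C_*=C_*(d,\alpha)$ such that almost surely, for all sufficiently large $L\in\N$, the interface of every minimizer for $G_L$ satisfies
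\begin{equation}\label{eq:main}
|x_n-y_n|\le(\log L)^{C_*}|x-y|^\alpha,\qquad x,y\in\Sigma.
\end{equation}
In particular, almost surely $H_L\le L^{(4-d)/4+o(1)}$ if $d\in\{2,3\}$, and $H_L\le L^{o(1)}$ if $d\ge4$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Suppose (A2) holds and $d\in\{2,3\}$. For every $\eps>0$ there is $c>0$ such that for all large $L$ and any measurable choice of the minimizer,
\[
\Pp\big\{W_L\le L^{(4-d)/5-\eps}\big\}\le L^{-c}.
\]
\end{theorem}

Thus, under (A2), with probability tending to one both heights lie between $L^{2/5-\eps}$ and $L^{1/2+\eps}$ in $\R^3$, and between $L^{1/5-\eps}$ and $L^{1/4+\eps}$ in $\R^4$. The predicted exponents are about $0.41$ and $0.22$, see \cite[Table~1]{DEHP}. In $\R^5$ and above, the exponent is zero.

\begin{remark}
These results concern exponents. We do not prove that the height diverges for $d=4$ or that it is tight for $d\ge5$, both of which are known for the harmonic model. Our proofs use isotropy and continuous deformations, so they do not apply to lattice models.
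\end{remark}

\section{Examples}\label{sec:examples}

Fix $k\in\N$. Let $F\ge1$ be a $C^2$ function on $(\R^n)^k$ that is invariant under simultaneous rotations and equals its maximum unless all its arguments lie in $B_1$. Set
\[
a_\omega(x)=\min\big\{F(y_1-x,\dots,y_k-x):\ y_1,\dots,y_k\in\omega\text{ distinct}\big\}.
\]
The case $k=1$, $F(w)=f(|w|^2)$ is (A2). With $k=2$ one can describe elongated defects joining nearby points.

All these weights satisfy (A1), and only \eqref{eq:dom} needs checking. If $a_\omega(x)=\max F$, it holds with $M_\omega(x)=0$. Otherwise, choose an optimal tuple and set $w_i=y_i-x\in B_1$. The points $\Phi y_i$ form a competitor for $a_{\Phi\omega}(\Phi x)$, and
\[
\Phi y_i-\Phi x=w_i+(\nabla\Phi(x)-I)w_i+O\Big(\sup_{B(x,1)}|\nabla^2\Phi|\Big).
\]
Taylor's formula gives \eqref{eq:dom} with $M_\omega(x)=\sum_i\nabla_iF(w)\otimes w_i$. The gradient of $a_\omega$ jumps where the optimal tuple changes, but this does not affect a one-sided bound.

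\section{Proof of the Main Result}\label{sec:upper}

Constants $c,C>0$ may depend on $d$, the medium, $\alpha$, and the test functions, matrices and balls held fixed in an argument. They never depend on $L$ or $\omega$. Unless stated otherwise, $U$ is a minimizer for $G_L(\omega)$ and $\Sigma$ is its interface.

\subsection{Density and concentration}

\begin{lemma}\label{lem:density}
Every ball $B=B(x,r)$ satisfies $P(U;B)\le Cr^d$. If $x\in\Sigma$, then
\[
|B\cap U|\ge cr^n,\qquad |B\setminus U|\ge cr^n,\qquad P(U;B)\ge cr^d .
\]
In particular, $\Hd(\Sigma\setminus\partial^*U)=0$.
\end{lemma}

\begin{proof}
Replacing $U$ by $\Pi$ inside $B$ gives an admissible set, and the first bound follows.

Let $x\in\Sigma$. If $B(x,r/2)$ contains a point $y\in\Pi\setminus\overline B_L$, then $U$ contains the wedge $\{w:\langle w-y,y\rangle>0,\ w_n<y_n\}$. Its opening is at least $\pi/2$, so $|B\cap U|\ge cr^n$. Otherwise, $U\setminus B(x,t)$ is admissible for $t<r/2$. Let $V(t)=|U\cap B(x,t)|>0$. The isoperimetric inequality and minimality give, for a.e.\ such $t$,
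\[
V(t)^{d/n}\le C\big(P(U;B(x,t))+V'(t)\big)\le CV'(t).
\]
Hence $V(r/2)\ge cr^n$. The complement is treated in the same way. The remaining claims follow from the relative isoperimetric inequality and Federer's theorem on the essential boundary.
\end{proof}

We use Talagrand's convex distance inequality \cite[Theorem~4.1.1]{T} in the following form. Suppose a function $F$ on a product probability space satisfies
\[
F(\omega')\le F(\omega)+\sum_{i:\,\omega_i\ne\omega_i'}c_i(\omega),\qquad\sum_ic_i(\omega)^2\le v,
\]
for all $\omega,\omega'$, with $c_i\ge0$. Then $F$ deviates from its median by $t$ or more with probability at most $4e^{-t^2/(4v)}$.

\begin{lemma}\label{lem:conc}
For $L\ge1$ and $t>0$, we have $\Pp\{|G_L-\E G_L|\ge t\}\le Ce^{-ct^2/L^d}$. If $\Psi$ is a volume-preserving Borel bijection of $\R^n$ equal to the identity outside a ball of radius $r\ge1$, then
\[
\Pp\big\{|G_L(\Psi\omega)-G_L(\omega)|\ge t\big\}\le Ce^{-ct^2/r^d}.
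\]
\end{lemma}

\begin{proof}
Let $Z$ be the union of the unit lattice cubes $Z_i$ meeting that ball, and condition on $\omega\setminus Z$. The restrictions of $\omega$ to the $Z_i$ are independent. Using the minimizer for $\omega$ as a competitor for $\omega'$, we may take
\[
c_i(\omega)=\Lambda\,P\big(U;\{x:\dist(x,Z_i)\le1\}\big).
\]
Lemma~\ref{lem:density} gives $c_i\le C$ and $\sum_ic_i\le Cr^d$, so $v\le Cr^d$. The variables $G_L(\omega)$ and $G_L(\Psi\omega)$ have the same conditional law, hence a common conditional median. This proves the second claim. The first follows by taking the ball $B_{L+1}$.
\end{proof}

\subsection{The bent environment}

Define the \emph{stress tensor} on $\partial^*U$ by
\[
T=a_\omega\,(I-\nu\otimes\nu)+M_\omega .
\]
It is bounded, and it is \emph{symmetric}. Indeed, \eqref{eq:dom} applied to the rotations $e^{tA}$, with $A$ antisymmetric, gives $0\le t\,M_\omega:A+Ct^2$ for small $t$ of both signs. Hence $M_\omega:A=0$.

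The tangential Jacobian of a map $\Phi$ as in (A1) is
$1+(I-\nu\otimes\nu):(\nabla\Phi-I)+O(|\nabla\Phi-I|^2)$.
The area formula and \eqref{eq:dom} therefore give, for bounded Borel $O$,
\begin{multline}\label{eq:deform}
E_{a_{\Phi\omega}}(\Phi U;\Phi O)\le E_{a_\omega}(U;O)+\int_{\Sigma\cap O}T:(\nabla\Phi-I)\,\dd\Hd\\
+C\int_{\Sigma\cap O}\sup_{B(x,2)}\big(|\nabla\Phi-I|^2+|\nabla^2\Phi|\big)\,\dd\Hd(x).
\end{multline}

Fix a smooth $2$-periodic function $\chi$ with $\chi(z)=z^2/2$ for $|z|\le1/2$. For $s\in C_c^\infty(\R^d)$, define the \emph{bending field}
\[
X(x)=\big(-\chi'(x_n)\nabla s(x'),\ s(x')+\chi(x_n)\Delta s(x')\big).
\]
It is divergence-free. The terms $\pm\nabla s$ cancel in the symmetric part of $\nabla X$, and for $|x_n|\le1/2$ we get
\begin{equation}\label{eq:strain}
\tfrac12\big(\nabla X+\nabla X^\top\big)=x_nQ(x')+O(x_n^2),\qquad
Q=\begin{pmatrix}-\nabla^2s&0\\0&\Delta s\end{pmatrix}.
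\end{equation}
The matrix $Q$ is traceless.

Given $p\in\R^n$ and $r\ge1$, let $\Phi_t$ be the flow of the field $X((x-p)/r)$. It preserves volume, and therefore the law of $\omega$. It is the identity outside the column $K=(p'+r\supp s)\times\R$.

To apply Lemma~\ref{lem:conc}, we need a version of $\Phi_t$ with bounded support. Since $\Phi_t$ commutes with the vertical translation by $2r$, reduction modulo $2r$ yields a volume-preserving bijection of the layer $\{-r\le x_n-p_n<r\}$. Extend it by the identity outside the layer and call the result $\Psi_t$.

\begin{lemma}\label{lem:bend}
There are $c,C$, depending on $s$, such that the following holds for $1\le|t|\le cr$. Suppose that all $x\in\Sigma$ within distance $2$ of $K$ satisfy $|x_n-p_n|\le r/4$, and that $\Phi_u(\Sigma\cap K)\subset B_L$ for $|u|\le|t|$. Then both $G_L(\Phi_t\omega)$ and $G_L(\Psi_t\omega)$ are at most
\[
G_L(\omega)+\frac tr\int_\Sigma T(x):(\nabla X)\Big(\frac{x-p}r\Big)\,\dd\Hd(x)+Ct^2r^{d-2}.
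\]
\end{lemma}

\begin{proof}
The set $\Phi_tU\triangle U$ lies in the region swept out by $\Sigma\cap K$, so $\Phi_tU$ is admissible. The flow satisfies
\[
\Big|\nabla\Phi_t(x)-I-\frac tr(\nabla X)\Big(\frac{x-p}r\Big)\Big|\le\frac{Ct^2}{r^2},\qquad|\nabla^2\Phi_t|\le\frac{C|t|}{r^2}.
\]
The error terms in \eqref{eq:deform} vanish at distance more than $2$ from $K$. The remaining part of $\Sigma$ has area at most $Cr^d$ by Lemma~\ref{lem:density}. This proves the bound for $\Phi_t\omega$. If $c$ is small, $\Phi_t\omega$ and $\Psi_t\omega$ coincide within distance $1$ of $\Phi_t\Sigma$. So the competitor has the same energy in both environments.
\end{proof}

\subsection{Rescaling and approximate linear domination}

We will glue sets in a standard way, see \cite[Chapter~16]{M}. Given sets $U,V$ and $0<r<r'$, there is $t\in(r,r')$ such that neither perimeter measure charges $\partial B_t$ and
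\begin{equation}\label{eq:glue}
P\big((U\cap B_t)\cup(V\setminus B_t);\partial B_t\big)\le\frac{|(U\triangle V)\cap(B_{r'}\setminus B_r)|}{r'-r}.
\end{equation}

Fix a countable dense family of pairs $(B,e)$, where $B$ is a closed ball and $e$ a unit vector. A sequence of continuous weights $a_j$ with values in $[1,\Lambda]$ \emph{homogenizes} if $m_{a_j}(B,e)\to\sigma v_d\varrho^d$ for each of these pairs, $\varrho$ being the radius of $B$. The following deterministic lemma is proved in Section~\ref{sec:hom}. Convergence of sets means convergence in $L^1_{\rm loc}$.

\begin{lemma}\label{lem:hom}
Suppose $(a_j)$ homogenizes, and let $O$ be bounded and open.
\begin{enumerate}
\item[(i)] If $U_j\to U$, then $\liminf_jE_{a_j}(U_j;O)\ge\sigma P(U;O)$.
\item[(ii)] For every $V$ there are $V_j\to V$ with $\limsup_jE_{a_j}(V_j;O)\le\sigma P(V;O)$, such that $V_j\triangle V$ is compactly contained in $O$ and lies within distance $o(1)$ of $\partial^*V$.
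\item[(iii)] Let $U_j\to U$ and let $\Omega$ be open. Suppose that for each closed ball in $\Omega$ and all large $j$, the set $U_j$ minimizes $E_{a_j}$ under changes in that ball. Then $U$ minimizes the perimeter under changes in such balls, and $E_{a_j}(U_j;\cdot)\to\sigma P(U;\cdot)$ vaguely in $\Omega$.
\end{enumerate}
\end{lemma}

Let $\mathcal A$ be the countable set of matrices $e^{tA}$, where $t$ is rational and $A$ is traceless with rational entries. Let $\mathcal S\subset C_c^\infty(\R^d)$ be a countable set such that every $s\in C_c^\infty(\R^d)$ is a $C^2$-limit of elements of $\mathcal S$ supported in any given neighborhood of $\supp s$. Put $C_*=2/\min\{1,\,4\alpha+d-4\}$. We call $(L_j,p_j,r_j)\in\N\times\Z^n\times\N$ a \emph{scaling sequence} if
\[
L_j\to\infty,\qquad|p_j|\le2L_j,\qquad(\log L_j)^{C_*}\le r_j\le3L_j .
\]

\begin{lemma}\label{lem:event}
Almost surely, every scaling sequence has the following properties.
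\begin{enumerate}
\item[(a)] For each $g\in\mathcal A$, the weights $a_j^g(x)=a_{g(\omega-p_j)}(r_jx)$ homogenize.
\item[(b)] For each $s\in\mathcal S$ and all large $j$, the maps $\Psi_t$ built from $s,p_j,r_j$ satisfy
\[
|G_{L_j}(\Psi_t\omega)-G_{L_j}(\omega)|\le r_j^{2\alpha+d-2},\qquad t=\pm r_j^\alpha.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For each $L$, there are at most $CL^{n+1}$ possible pairs $(p,r)$. Fix $g$, $(B,e)$ and a rational $\kappa>0$. Since $\det g=1$, the variable $m_{a_{g(\omega-p)}}(rB,e)$ has the law of $G_{r\varrho}$. By Theorem~\ref{thm:sigma} and Lemma~\ref{lem:conc}, for large $r$ it differs from $\sigma v_d(r\varrho)^d$ by more than $\kappa r^d$ with probability at most $Ce^{-cr^d}$. For fixed $s$, Lemma~\ref{lem:conc} shows that the inequality in (b) fails with probability at most $C\exp(-cr^{4\alpha+d-4})$. Both bounds are at most $Ce^{-c(\log L)^2}$. A union bound and the Borel--Cantelli lemma finish the proof.
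\end{proof}

For the rest of this section, fix $\omega$ in this event. Given a scaling sequence and minimizers for $G_{L_j}(\omega)$, we apply the map $x\mapsto(x-p_j)/r_j$. Denote the images of the minimizer, its interface and $B_{L_j}$ by $U_j$, $\Sigma_j$ and $\Omega_j$. Let $T_j$ be the image of the matrix-valued measure $r_j^{-d}\,T\,\dd\Hd$ on the interface. Write $a_j=a_j^I$ and $\mu_j=E_{a_j}(U_j;\cdot)$. Then $|T_j|\le C\mu_j$.

The next lemma is the counterpart of the gradient formula of \cite{BE}, and is obtained by the same comparison.

\begin{lemma}\label{lem:stress}
Suppose $U_j\to\Pi$, and every compact subset of an open set $\Omega$ lies in $\Omega_j$ for large $j$. Then for every continuous traceless matrix field $R$ with compact support in $\Omega$,
\[
\int R:\dd T_j\longrightarrow-\sigma\int_{\R^d}R_{nn}(x',0)\,\dd x'.
\]
\end{lemma}

\begin{proof}
Let $\mu=P(\Pi;\cdot)$. By Lemma~\ref{lem:hom}(iii), $\mu_j\to\sigma\mu$ in $\Omega$. Let $T_\infty$ be a subsequential vague limit of $T_j$ in $\Omega$. Then $|T_\infty|\le C\mu$.

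Take an open ball $O$ with closure in $\Omega$, and note that $\mu(\partial O)=0$. For $g=e^{tA}\in\mathcal A$ with $t$ small, \eqref{eq:deform} gives
\[
E_{a_j^g}(gU_j;gO)\le\mu_j(O)+t\,T_j(O):A+Ct^2\mu_j(O).
\]
By Lemmas~\ref{lem:event}(a) and~\ref{lem:hom}(i), the lower limit of the left side is at least
\[
\sigma P(g\Pi;gO)=\sigma|g^{-\top}e_n|\,\mu(O)=\sigma\big(1-tA_{nn}+O(t^2)\big)\mu(O).
\]
Therefore $t\,\big(T_\infty(O):A+\sigma A_{nn}\mu(O)\big)\ge-Ct^2$ for small rational $t$ of both signs, so the bracket vanishes. As $O$ is arbitrary, $T_\infty:A=-\sigma A_{nn}\mu$. By linearity, this holds for every traceless $A$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

Suppose \eqref{eq:main} fails along a sequence $L_j\to\infty$. Let $N_j>(\log L_j)^{C_*}$ be the supremum of $|x_n-y_n|/|x-y|^\alpha$ over distinct points of the corresponding interface. The \emph{equator} $\partial B_{L_j}\cap\{x_n=0\}$ belongs to the interface. In a pair with different heights, a point outside $\overline B_{L_j}$ can be replaced by a closer point of the equator. Also, the ratio is at most $|x-y|^{1-\alpha}$. So the supremum is attained at a pair $x^j,y^j\in\overline B_{L_j}$, and $|x^j-y^j|\ge N_j^{1/(1-\alpha)}$.

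Let $r_j=\lceil|x^j-y^j|\rceil$, and let $p_j$ be a lattice point nearest to $x^j$. This is a scaling sequence. Set $b_j=N_jr_j^{\alpha-1}\le1$. Points $x,y\in\Sigma_j$ satisfy
\[
|x_n-y_n|\le b_j|x-y|^\alpha\le b_j|x'-y'|^\alpha+b_j|x_n-y_n|^\alpha .
\]
Considering which of the last two terms is larger, we obtain
\begin{equation}\label{eq:holder}
|x_n-y_n|\le2b_j|x'-y'|^\alpha+(2b_j)^{1/(1-\alpha)},\qquad x,y\in\Sigma_j .
\end{equation}
The images $\bar x^j,\bar y^j$ of the extremal pair satisfy
\begin{equation}\label{eq:pair}
|\bar x^j|\le\frac{C}{r_j}=o(b_j),\qquad|\bar x^j-\bar y^j|\to1,\qquad\frac{|\bar x^j_n-\bar y^j_n|}{b_j}\to1.
\end{equation}
We pass to subsequences freely. By Lemma~\ref{lem:density}, we may assume that $U_j\to U_\infty$, and also that $b_j\to b\in[0,1]$.

We next describe the limit of the domains. If $\dist(\bar x^j,\partial\Omega_j)\to\infty$, set $\Omega=\R^n$. Otherwise we may assume that this distance is bounded. Let $\ell_j$ be the distance from $\bar x^j$ to the rescaled equator. The height of $\bar x^j$ above the equatorial plane is at most $\ell_j^\alpha$ in absolute value. A point of a sphere at height $z$ is within $\sqrt2|z|$ of the equator. Hence $\ell_j\le\sqrt2\,\ell_j^\alpha+C$, and $\ell_j$ is bounded. So we may assume that the equatorial planes converge, and that $\Omega_j$ converges to a set $\Omega$. This set is either a ball centered on the limiting plane or a half-space with vertical boundary. In all cases, every compact subset of $\Omega$ lies in $\Omega_j$ for large $j$.

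\medskip\noindent\textbf{Case 1: $b=0$.}
Here $(2b_j)^{1/(1-\alpha)}=o(b_j)$. By \eqref{eq:holder}, \eqref{eq:pair} and the Arzel\`a--Ascoli argument, there is $h:\R^d\to\R$ with $|h(x')-h(y')|\le2|x'-y'|^\alpha$ such that
\begin{equation}\label{eq:conv}
\sup\big\{|x_n/b_j-h(x')|:\ x\in\Sigma_j,\ |x'|\le\varrho\big\}\to0,\qquad\varrho>0.
\end{equation}
By \eqref{eq:pair}, $h$ is not constant. Also, $U_\infty=\Pi$. If $\Omega\ne\R^n$, the limiting equatorial plane is $\{x_n=0\}$, and $h$ is constant outside $\Omega'=\{x':(x',0)\in\Omega\}$.

Let $s\in\mathcal S$ be supported in $\Omega'$, and let $t=\pm r_j^\alpha$. Since $|t|=o(r_j)$, \eqref{eq:conv} shows that Lemma~\ref{lem:bend} applies for large $j$. Together with Lemma~\ref{lem:event}(b), it gives
\[
-r_j^{2\alpha+d-2}\le t\,r_j^{d-1}\int\nabla X:\dd T_j+Cr_j^{2\alpha+d-2}.
\]
Using both signs of $t$, we find
\begin{equation}\label{eq:small}
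\frac1{b_j}\Big|\int\nabla X:\dd T_j\Big|\le\frac{Cr_j^{\alpha-1}}{b_j}=\frac C{N_j}\to0.
\end{equation}
On the other hand, $T_j$ is symmetric and has bounded mass over $\supp s$. By \eqref{eq:strain} and \eqref{eq:conv},
\[
\frac1{b_j}\int\nabla X:\dd T_j=\int h(x')Q(x'):\dd T_j+o(1).
\]
Apply Lemma~\ref{lem:stress} to $hQ$ multiplied by a cutoff in $x_n$. The right side converges to $-\sigma\int h\,\Delta s$. By \eqref{eq:small}, $\int h\,\Delta s=0$, so $h$ is harmonic in $\Omega'$.

But $h$ grows sublinearly and is constant outside $\Omega'$. If $\Omega'=\R^d$, it is constant by Liouville's theorem. If $\Omega'$ is a half-space, the same follows after odd reflection. If $\Omega'$ is a ball, it follows from the maximum principle. This is a contradiction.

\medskip\noindent\textbf{Case 2: $b>0$.}
The volume bounds of Lemma~\ref{lem:density} pass to the limit. Thus every neighborhood of each of the points $\lim\bar x^j$ and $\lim\bar y^j$ meets both $U_\infty$ and its complement in positive volume. The heights of these points differ by $b$. To reach a contradiction, it suffices to show that $U_\infty$ is a horizontal half-space.

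Suppose first that $\Omega=\R^n$. By Lemma~\ref{lem:hom}(iii), $U_\infty$ is a perimeter minimizer. By \eqref{eq:holder},
\[
U_\infty\triangle\Pi\subset\{|x_n|\le C(1+|x'|)^\alpha\}.
\]
Comparison with $\Pi$ through \eqref{eq:glue} gives $P(U_\infty;B(x,r))\le(v_d+o(1))r^d$ as $r\to\infty$, for any fixed $x$. Take $x\in\partial^*U_\infty$. By the monotonicity formula \cite[Chapter~28]{M}, the ratio $r^{-d}P(U_\infty;B(x,r))$ is nondecreasing, and it is constant only for cones with vertex $x$. It tends to $v_d$ as $r\to0$, so it is constant. Hence $U_\infty$ equals its blow-up at $x$, which is a half-space. By the last display, this half-space is horizontal.

Now suppose that $\Omega\ne\R^n$. Choose coordinates in which the limiting equatorial plane is $\{x_n=0\}$ and $\Omega\subset\{x_1>0\}$. Over any bounded set of $x'$ and for large $j$, the interface $\Sigma_j$ is flat, at height $o(1)$, where $x_1\le-1$. By \eqref{eq:holder}, it satisfies
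\begin{equation}\label{eq:growth}
|x_n|\le C(2+x_1)^\alpha\qquad\text{where }x_1\ge-1 .
\end{equation}
Fix $\gamma\in(\alpha,1)$. Let $\psi>0$ be a smooth function on $\R^d$ with
\[
\psi(x')=(2+x_1)^\gamma+c_1(1+|x'|^2)^{\gamma/2}\qquad\text{for }x_1\ge-1.
\]
If $c_1>0$ is small, then $\Delta\psi\le-c|\nabla^2\psi|<0$ and $|\nabla\psi|\le C$ for $x_1\ge-1$. For small $\kappa>0$, define
\[
V=\{x_n<\kappa\psi(x')\},\qquad Y=\frac{(-\kappa\nabla\psi,1)}{\sqrt{1+\kappa^2|\nabla\psi|^2}} .
\]
The unit field $Y$ extends the outer normal of $V$, and $\dv Y>0$ for $x_1\ge-1$.

By \eqref{eq:growth}, there is a large ball $O$ that compactly contains $U_\infty\setminus V$ and has the following property. Near $\partial O$, the sets $U_j$ with large $j$ lie in $V$, at a distance from $\partial V$ that is bounded below. Take $V_j$ from Lemma~\ref{lem:hom}(ii). For large $j$, we have $U_j\subset V_j$ near $\partial O$. Since $\psi>0$, the set $V_j$ also contains the part of $O$ below the equatorial plane. So replacing $U_j$ by $U_j\cap V_j$ in $O$ is admissible. Minimality of $U_j$ and the inequality
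\[
E_{a_j}(U_j\cap V_j;O)+E_{a_j}(U_j\cup V_j;O)\le E_{a_j}(U_j;O)+E_{a_j}(V_j;O)
\]
yield $E_{a_j}(U_j\cup V_j;O)\le E_{a_j}(V_j;O)$. By Lemma~\ref{lem:hom}(i) and (ii), $P(U_\infty\cup V;O)\le P(V;O)$. The divergence theorem now gives
\[
\int_{U_\infty\setminus V}\dv Y\le P(U_\infty\cup V;O)-P(V;O)\le0 .
\]
Since $U_\infty\setminus V\subset\{x_1\ge0\}$, this set is null. Letting $\kappa\to0$, we get $U_\infty\subset\Pi$. The same argument for the complements gives $U_\infty=\Pi$.

Both cases are impossible, so \eqref{eq:main} holds. Taking $y$ on the equator and letting $\alpha$ decrease along a sequence gives the bounds on $H_L$.\qed

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

The exponent comes from the Flory balance used in \cite{DEHP}. Bending by $h$ costs $h^2L^{d-2}$, while a barely detectable change of the environment in a slab of height $h$ gains $(L^d/h)^{1/2}$. The use of such changes to prove anticoncentration is as in \cite{Ch}.

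We may assume $\eps<(4-d)/5$. Let $\theta=\eps/2$, $\eta=\theta/(2d+7)$, and
\begin{gather*}
h=L^{(4-d)/5-\eps},\qquad\tau=hL^\theta,\qquad m=\lfloor L^\eta\rfloor,\qquad\rho=L^{-\eta},\\
\delta=L^{-2\eta}(hL^d)^{-1/2},\qquad\Gamma=\delta L^d\rho^{2d+3}.
\end{gather*}
Let $L$ be large, $G=G_L$, and $A=\{W_L\le h\}$. Under (A2), adding points to $\omega$ cannot increase $G$.

\medskip\noindent\textbf{Bending.}
Take $s\in C_c^\infty(D_{1/2})$ with $s=1$ on $D_{1/4}$, and build $\Phi_t$ with $p=0$ and $r=L$. On $D_{L/4}\times\R$, the map $\Phi_t$ is the translation by $te_n$. On $A$, the lower area bound of Lemma~\ref{lem:density} forces $H_L\le L/4$. By Lemma~\ref{lem:bend}, \eqref{eq:strain} and the symmetry of $T$, for $\omega\in A$ and $\tau\le|t|\le m\tau$,
\[
G(\Phi_t\omega)-G(\omega)\le C\big(|t|h+t^2\big)L^{d-2}\le\beta:=C(m\tau)^2L^{d-2}.
\]
Our choice of parameters gives $\Gamma/\beta\ge cL^{5\eps/2-3\theta}=cL^\eps$.

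Fix $k\in\{1,\dots,m\}$, and let $\Phi=\Phi_{k\tau}$ and $A_k=\{\omega\in A:\Phi\omega\in A\}$. Applying the last display to $\omega$ and to $\Phi\omega$, we get
\begin{equation}\label{eq:two}
|G(\Phi\omega)-G(\omega)|\le\beta,\qquad\omega\in A_k .
\end{equation}
We claim that
\begin{equation}\label{eq:Ak}
\Pp(A_k)\le CL^{-\eta}.
\end{equation}
This implies the theorem. Indeed, let $J$ be the number of $l\in\{1,\dots,m\}$ with $\Phi_{l\tau}\omega\in A$. Since the flow preserves $\Pp$,
\[
m^2\Pp(A)^2\le\E J^2\le m+Cm^2L^{-\eta}.
\]

\medskip\noindent\textbf{Adding points.}
On $A$, choose a point of $\Sigma$ on each vertical line over $5\Z^d\cap D_{L/5}$. By Lemma~\ref{lem:density}, the absolute heights of these points sum to at most $ChL^d$. So there is a constant $C_1$ such that at least $cL^d$ of them satisfy $|x_n|\le C_1h-2$. We call those points \emph{marked}.

Let $S=D_{L/4}\times(-C_1h,C_1h)$. Set $\omega_0=\omega$, and obtain $\omega_{i+1}$ from $\omega_i$ by adding an independent Poisson process of intensity $\delta$ in $S$. By Pinsker's inequality, for $i\le m$ the total variation distance between the laws of $\omega_i$ and $\omega$ is at most
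\begin{equation}\label{eq:TV}
Cm\delta|S|^{1/2}\le CL^{-\eta}.
\end{equation}
Call a configuration \emph{sparse} if every unit ball contains at most $\log L$ of its points in $B_L$. All of $\omega_0,\dots,\omega_m$ are sparse with probability at least $1-L^{-1}$.

Suppose $\omega_i\in A$ is sparse, and let $\Sigma$ be its interface. Within distance $1$ of a marked point, $\Sigma$ has area at least $c$. At most $C\rho^d\log L$ of this area lies within $4\rho$ of $\omega_i$. So near each marked point there is $x\in\Sigma$ with $\dist(x,\omega_i)\ge4\rho$. A new point in $B(x,\rho)$ lowers the weight throughout that ball by at least $f(9\rho^2)-f(4\rho^2)\ge c\rho^2$. It thus lowers the energy of $\Sigma$ by at least $c\rho^{d+2}$.

These balls are disjoint and lie in $S$. The number of them that receive a point is binomial with mean at least $c\delta L^d\rho^{d+1}\ge cL^\eps$. Hence there is $c_0>0$ such that, outside an event of probability $Ce^{-cL^\eps}$,
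\begin{equation}\label{eq:gain}
G(\omega_i)-G(\omega_{i+1})\ge c_0\Gamma\qquad\text{for all }i<m\text{ with }\omega_i\in A\text{ sparse.}
\end{equation}

\medskip\noindent\textbf{The effect on the bent environment.}
Suppose $\omega_j\in A_k$ is sparse, and let $\Sigma'$ be the interface for $\Phi\omega_j$. Its area in $\{x_n\ge\tau/2\}$ is at most $2L^{d-\theta}$. The set $\Phi S$ is a translate of $S$ lying in $\{x_n\ge3\tau/4\}$. By Lemma~\ref{lem:density}, at most $CL^{d-\theta}\log L$ points of $\Phi(\omega_j\cap S)$ are within distance $1$ of $\Sigma'$.

Given $\omega_j$, each point of $\omega_j\cap S$ is an added point with probability at most $m\delta/\lambda$. Deleting the added points raises the energy of $\Sigma'$ by at most $C$ times the number of those within distance $1$ of it. Therefore
\[
\E\big[G(\Phi\omega_0)-G(\Phi\omega_j)\,\big|\,\omega_j\big]\le Cm\delta L^{d-\theta}\log L\le C\Gamma L^{-3\eta}\log L .
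\]
The difference on the left is nonnegative. By Markov's inequality and a union bound, outside an event of probability $CL^{-\eta}$,
\begin{equation}\label{eq:loss}
G(\Phi\omega_0)-G(\Phi\omega_j)\le c_0\Gamma/2\qquad\text{for all }j\le m\text{ with }\omega_j\in A_k\text{ sparse.}
\end{equation}

Suppose all the configurations are sparse and \eqref{eq:gain}, \eqref{eq:loss} hold. If $\omega_i,\omega_j\in A_k$ with $i<j$, then monotonicity and \eqref{eq:two} give
\[
c_0\Gamma\le G(\omega_i)-G(\omega_j)\le2\beta+G(\Phi\omega_i)-G(\Phi\omega_j)\le2\beta+c_0\Gamma/2 .
\]
This is impossible for large $L$. So with probability at least $1-CL^{-\eta}$, at most one of $\omega_1,\dots,\omega_m$ belongs to $A_k$. Hence $\sum_{i=1}^m\Pp\{\omega_i\in A_k\}\le1+CmL^{-\eta}$. Together with \eqref{eq:TV}, this proves \eqref{eq:Ak}.\qed

\section{Proof of Theorem~\ref{thm:sigma} and Lemma~\ref{lem:hom}}\label{sec:hom}

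The arguments here are standard: subadditivity and the blow-up method of Fonseca and M\"uller \cite{FM}. We include them because Lemma~\ref{lem:hom} is applied along sequences of moving centers.

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
The function $\phi(L)=\E G_L/(v_dL^d)$ takes values in $[1,\Lambda]$. Let $\sigma=\liminf_{L\to\infty}\phi(L)$. Consider disjoint closed $d$-dimensional balls of radii $\varrho_i$ in $D_L$. Using minimizers in the corresponding $n$-dimensional balls and $\Pi$ elsewhere, we get
\[
\E G_L\le\sum_i\phi(\varrho_i)v_d\varrho_i^d+\Lambda\Big(v_dL^d-\sum_iv_d\varrho_i^d\Big).
\]
Given $\kappa>0$, choose a long, rapidly increasing finite sequence of radii with $\phi\le\sigma+\kappa$. For large $L$, pack $D_L$ with balls of these radii, starting from the largest. Each generation covers a fixed fraction of the volume that is left, so the uncovered fraction can be made smaller than $\kappa$. Thus $\limsup\phi\le\sigma+\kappa+\Lambda\kappa$.
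\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hom}]
Suppose $B\subset\tilde B$ and $(\tilde B,\tilde e)$ is close to $(B,e)$. Extending a minimizer in $B$ by the half-space of $(\tilde B,\tilde e)$ gives $m_a(\tilde B,\tilde e)\le m_a(B,e)+o(1)$, uniformly in $a$. Approximating a ball from inside and outside, we see that $m_{a_j}(B,e)\to\sigma v_d\varrho^d$ for \emph{all} pairs $(B,e)$.

(i) Pass to a subsequence that realizes the lower limit, assumed finite, and along which $E_{a_j}(U_j;\cdot)$ converges vaguely in $O$ to a measure $\mu$. Let $x\in\partial^*U\cap O$ and $\kappa\in(0,1)$. Use \eqref{eq:glue} to glue $U_j$ inside to $\Pi(x,\nu(x))$ outside, between the radii $(1-\kappa)r$ and $r$ around $x$. As $j\to\infty$, we obtain
\[
\sigma v_dr^d\le\mu\big(\overline{B(x,r)}\big)+C\kappa r^d+\frac{\Lambda}{\kappa r}\,\big|(U\triangle\Pi(x,\nu(x)))\cap B(x,r)\big|.
\]
By De Giorgi's blow-up theorem, the last term is $o(r^d)$ and $P(U;\overline{B(x,r)})\sim v_dr^d$ as $r\to0$. Letting $r\to0$ and then $\kappa\to0$, and differentiating measures, we get $\mu\ge\sigma P(U;\cdot)$ in $O$.

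(ii) Let $\kappa>0$. By the blow-up theorem and Fubini's theorem, every $x\in\partial^*V\cap O$ is the center of closed balls $B\subset O$ of arbitrarily small radius $r<\kappa$ with the following properties:
\begin{itemize}
\item $v_dr^d\le(1+\kappa)P(V;B)$ and $P(V;\partial B)=0$;
\item the traces of $V$ and $\Pi(x,\nu(x))$ on $\partial B$ differ on a set of area at most $\kappa r^d$.
\end{itemize}
By the Vitali--Besicovitch theorem, finitely many disjoint balls of this kind cover all but $\kappa$ of the perimeter of $V$ in $O$. In each of them, replace $V$ by a minimizer for $m_{a_j}(B,\nu(x))$. This changes $V$ by a volume of at most $C\kappa$. The upper limit of the energies is at most $\sigma P(V;O)+C\kappa$, where $C$ depends on $P(V;O)$. Now let $\kappa\to0$ slowly with $j$.

(iii) Minimality bounds the measures $E_{a_j}(U_j;\cdot)$ locally in $\Omega$. Let $\mu$ be a subsequential vague limit. As in (i), $\mu\ge\sigma P(U;\cdot)$. Let $O$ be an open ball with closure in $\Omega$ and $P(U;\partial O)=0$, and let $V\triangle U$ be compactly contained in $O$.

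Take $V_j$ from (ii), and glue it to $U_j$ in a thin annulus just outside $O$. There $V_j=U$, so the cost \eqref{eq:glue} tends to zero. Use the minimality of $U_j$, let $j\to\infty$, and then shrink the annulus. This gives
\[
\sigma P(U;O)\le\mu(O)\le\sigma P(V;O).
\]
So $U$ is a minimizer. Taking $V=U$ shows that $\mu=\sigma P(U;\cdot)$ in $\Omega$.
\end{proof}

\end{document}
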